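\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\dv}{div}

\title[Constant mean curvature in a half-space]
{Asymmetric hypersurfaces of constant mean curvature in a half-space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53A10; Secondary 53C42, 31C20}
\keywords{Constant mean curvature, Alexandrov reflection, half-space,
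gluing, transient network}

\begin{document}
\begin{abstract}
For every $n\ge3$ we construct connected properly embedded hypersurfaces
of nonzero constant mean curvature in $\R^{n+1}$ that lie in a slab and
have no parallel hyperplane of symmetry. We also construct examples that
lie in a half-space and in no slab. All have bounded curvature and
Euclidean volume growth. Hence the half-space symmetry conjecture is false
in every ambient dimension greater than three.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

The structure theory of embedded surfaces of constant mean curvature
\cite{Meeks1988,KKS1989,KK1993,RR2010} leads to the following half-space
conjecture. It is customarily stated for surfaces in $\R^3$; we state it
in all dimensions.

\begin{conjecture}\label{conj:halfspace}
A connected properly embedded hypersurface of nonzero constant mean
curvature in a half-space of $\R^{n+1}$, $n\ge2$, is symmetric about a
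hyperplane parallel to the boundary of the half-space. In particular, it
lies in a slab.
\end{conjecture}

The evidence comes from the reflection method. Alexandrov
\cite{Alexandrov1962} settled the compact case, and his argument also
covers hypersurfaces that are compact modulo translations parallel to the
boundary, such as the doubly periodic surfaces of Lawson
\cite{Lawson1970}. Korevaar, Kusner and Solomon \cite{KKS1989} proved
rotational symmetry for hypersurfaces within bounded distance of a line.
These arguments work in every dimension.

More is known for surfaces. The conjecture holds for finite topology by
\cite{KKS1989}, and this is the starting point of the classification of
coplanar surfaces by Grosse-Brauckmann, Kusner and Sullivan
\cite{GKS2007}. Ros and Rosenberg \cite{RR2010} proved a maximum
principle at infinity and studied symmetric surfaces in a thin slab. Meeks
and Tinaglia \cite{MT2010} obtained planes of symmetry for certain limits
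of translates of surfaces with bounded curvature.

We disprove Conjecture~\ref{conj:halfspace} for all $n\ge3$. Its two
conclusions fail separately.

\begin{theorem}\label{thm:main}
Let $n\ge3$, $H>0$ and $W>0$. There are connected properly embedded
hypersurfaces $M_1,M_2\subset\R^{n+1}$ of constant mean curvature $H$, with
bounded second fundamental form and volume growth $O(R^n)$, such that
\begin{enumerate}
\item $M_1$ lies in a half-space, but in no slab;
\item $M_2$ lies in a slab, but in no slab of width $W$, and it is not
symmetric about any hyperplane parallel to the slab.
\end{enumerate}
For $n=3$, the hypersurface $M_2$ has no hyperplane of symmetry at all.
\end{theorem}

The case $n=2$ is not treated here. Remark~\ref{rem:plane} explains why the
construction does not apply to it.

It is enough to work in $\R^4$ and then take products. The examples are
unions of unit spheres joined by small necks. A cubic lattice of such
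spheres in a horizontal hyperplane behaves like a membrane under tension.
We pull on one of its spheres through a vertical column of spheres. The
Green function of $\Z^3$ is bounded, so the membrane moves only a bounded
distance.

Our conventions are as follows. For a unit normal $\nu$ we put $A=D\nu$ and
$H=\operatorname{tr}A$, so the unit sphere in $\R^4$ has $H=3$. A normal
variation $w\nu$ changes $H$ to first order by $-(\Delta+|A|^2)w$. The
standard basis is $\be_1,\dots,\be_4$, and $\R^3=\be_4^\perp$ is called
horizontal. The letters $c,C$ and the symbol $O(\cdot)$ involve only
absolute positive constants.

\begin{definition}\label{def:network}
A \emph{network} is a graph in $\R^4$ whose edges are unit segments, such
that any two edges at a vertex are orthogonal or opposite. For $Q\in SO(3)$
and an integer $m\ge2$, the network $\Gamma_m$ consists of the two cubic
lattices $\Z^3$ and $Q\Z^3+m\be_4$, called \emph{layers}, and the path with
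vertices $0,\be_4,\dots,m\be_4$, called the \emph{column}. The network
$\Gamma_\infty$ consists of the layer $\Z^3$ and the infinite column
$0,\be_4,2\be_4,\dots$.
\end{definition}

Theorem~\ref{thm:main} follows from the next realization theorem.

\begin{theorem}\label{thm:realization}
Let $2\le m\le\infty$, and let $\eps>0$ be sufficiently small. There are
points $c_i\in\R^4$, indexed by the vertices of $\Gamma_m$, and a connected
properly embedded hypersurface $M\subset\R^4$ with $H=3$, bounded curvature
and cubic volume growth, with the following properties.
\begin{enumerate}
\item If $i,j$ are adjacent, then $|c_j-c_i-2(j-i)|\le C\sqrt\eps$.
\item For each layer there is a linear map $\Lambda:\R^3\to\R^3$ with
$|\Lambda-2\Id|\le C\eps$ such that $|c_j-c_i-\Lambda(j-i)|\le C\eps$ for
all vertices $i,j$ of that layer.
\item $M$ is within Hausdorff distance $C\sqrt\eps$ of the union of the unit
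spheres centered at the $c_i$.
\item The set $\{|A|\ge10\}\subset M$ is within Hausdorff distance
$C\sqrt\eps$ of the set of points $(c_i+c_j)/2$, with $i,j$ adjacent.
\end{enumerate}
\end{theorem}

The construction of constant mean curvature surfaces from balanced graphs
is due to Kapouleas \cite{Kapouleas1990}. The closest earlier result is that
of Breiner and Kapouleas \cite{BK2021}, who realized finite balanced graphs
with rays in higher dimensions; see also Jleli \cite{Jleli2009}. Our use of
weighted spaces on the necks, with geometric parameters accounting for the
low modes, follows Mazzeo, Pacard and Pollack \cite{MP2001,MPP2001}. The
last obstruction is removed by the balancing formula of \cite{KKS1989}.
Sequence spaces were used to open infinitely many nodes by Traizet
\cite{Traizet2013}. The dependence on dimension has a model in the
half-space theorem for minimal surfaces \cite{HM1990}, which fails for
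$n\ge3$ because the catenoid then lies in a slab.

For Theorem~\ref{thm:realization}, an estimate of the error on each edge is
not enough. Infinitely many cycles must close exactly, and the vertical
errors must not accumulate along arbitrarily long paths. We first solve the
mean curvature equation modulo one vector at each vertex, allowing each
piece its own origin. The solution depends on distant parameters with
exponential decay. Closing the cycles and balancing the forces then become
conditions in two complementary subspaces of $\ell^2$. After an anisotropic
rescaling, this discrete problem is uniformly coercive.

Section~\ref{sec:necks} describes the necks and the approximate pieces.
Section~\ref{sec:correction} corrects their mean curvature. In
Section~\ref{sec:realization} we solve the discrete problem and prove
Theorem~\ref{thm:realization}. Theorem~\ref{thm:main} is deduced in
Section~\ref{sec:slabs}.

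\section{Necks and cells}\label{sec:necks}

\subsection{Delaunay necks}

Fix $r_0=1/20$. For small $a>0$ and $|\xi|\le3r_0$, put
$$
 r=\sqrt{a^2+\xi^2},\qquad q=\frac ar,\qquad \psi=r+q^2-rq^3,
$$
and
$$
 \beta=\Bigl[(1+\psi)\Bigl(1-r-\frac{rq^2}{1+q}\Bigr)\Bigr]^{-1/2},\qquad
 z_a(\xi)=\int_0^\xi\beta\psi\,d\xi .
$$
Both $\psi$ and $\beta$ are smooth functions of
$(r,q)\in[0,1/5]\times[0,1]$. Moreover,
\begin{equation}\label{eq:psi}
 c\le\beta\le C,\qquad r+\tfrac12q^2\le\psi\le\min\{1,r+q^2\}.
\end{equation}
Since $1-\psi=(1-q^2)(1-r-rq^2/(1+q))$ and $(dr/d\xi)^2=1-q^2$, the curve
$\xi\mapsto(r,z_a)$ has speed $\beta$. With a dot denoting the arclength
derivative, $\dot z_a=\psi$ and $\dot r^2=1-\psi^2$.

Orient the hypersurface $(r\theta,z_a)$, $\theta\in S^2$, by the normal
pointing away from the axis. As $r^2\psi=r^3+a^2-a^3$, its principal
curvatures are
\begin{equation}\label{eq:curvatures}
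 \frac\psi r,\qquad\frac\psi r,\qquad \frac{d\psi}{dr}=3-\frac{2\psi}r .
\end{equation}
Thus $H=3$. This is the neck of the Delaunay hypersurface with waist radius
$a$. Define
$$
 \ell(a)=z_a(r_0)-1+\sqrt{1-r_0^2}.
$$

\begin{lemma}\label{lem:neck}
For $0\le\xi\le3r_0$, the differences
\begin{equation}\label{eq:differences}
 r-\xi,\qquad 1+\ell(a)-z_a(\xi)-\sqrt{1-\xi^2}
\end{equation}
are $O(a)$. For $r_0/2\le\xi\le3r_0$, each is $a^2$ times a function of
$(a,\xi)$ that is smooth up to $a=0$. Furthermore, $\ell(a)=O(a)$ and
\begin{equation}\label{eq:length}
 \ell'(a)=\kappa+O\bigl(a\log(1/a)\bigr),\qquad
 \kappa=\int_0^\infty\frac{dx}{\sqrt{(1+x^2)(2+x^2)}}>0 .
\end{equation}
\end{lemma}

\begin{proof}
The function $\beta\psi$ has no term linear in $q$. Evaluating it at $q=0$
and at $r=0$ gives
$$
 \beta\psi=\frac r{\sqrt{1-r^2}}+\frac{q^2}{\sqrt{1+q^2}}+rq^2Y(r,q)
$$
with $Y$ smooth. The assertions about \eqref{eq:differences} and the bound
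on $\ell$ follow from $r-\xi=a^2/(r+\xi)$ and $\int q^2\,d\xi=O(a)$, since
the second difference vanishes at $\xi=r_0$.

We have $\partial_ar=q$ and $\partial_aq=(1-q^2)/r$. The $a$-derivatives of
the first and third terms are therefore $O(q)$, and
$\int_0^{r_0}q\,d\xi=O(a\log(1/a))$. The middle term has integral
$$
 a\int_0^{r_0/a}\frac{dx}{\sqrt{(1+x^2)(2+x^2)}},
$$
whose derivative is $\kappa+O(a)$.
\end{proof}

\subsection{The cells of a network}

Let $\Gamma$ be a network, with graph distance $d$. Write $E_i$ for the set
of oriented edges leaving the vertex $i$. If $e$ runs from $i$ to $j$, put
$\omega_e=j-i$ and denote the reversed edge by $\bar e$. Fix \emph{sizes}
$\eps_e=\eps_{\bar e}\in(0,\eps]$. Up to orthogonal maps, there are finitely
many possibilities for $\{\omega_e:e\in E_i\}$. Our constants will thus be
independent of the network and its sizes.

Near $\omega_e\in S^3$ use the polar coordinates
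$$
 x=\xi\theta+\sqrt{1-\xi^2}\,\omega_e,\qquad
 0\le\xi\le3r_0,\quad \theta\in S^3\cap\omega_e^\perp .
$$
The \emph{cell} $C_i$ is obtained from $S^3$ by replacing each $\omega_e$,
$e\in E_i$, with the boundary sphere $\{\xi=0\}$. We keep the notation $x$
for the natural map $C_i\to S^3$. Join adjacent cells so that the
coordinates $(\xi,\theta)$ of $e$ continue as the coordinates
$(-\xi,\theta)$ of $\bar e$. This gives a smooth $3$-manifold $N$. Put
$$
 N_e=\{|\xi|\le r_0\},\qquad K_i=C_i\cup\bigcup_{e\in E_i}N_e .
$$

An \emph{admissible parameter} $p$ assigns to each oriented edge a pair
$p_e=(s_e,t_e)\in\R\times\omega_e^\perp$ with
$$
 s_{\bar e}=s_e,\qquad t_{\bar e}=-t_e,\qquad |p_e|\le\eps^{1/4}.
$$
It determines a waist radius and a rotation,
$$
 a_e=\eps_e\exp s_e,\qquad R_e=\exp\Omega_e,\qquad
 \Omega_e=t_e\omega_e^{T}-\omega_et_e^{T},
$$
which do not depend on the orientation of $e$. We also use small vectors
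$b_e\in\R^4$, with no relation between $b_e$ and $b_{\bar e}$.

Fix a cutoff $\chi(\xi)\in[0,1]$ equal to one for $\xi\le r_0$ and to zero
for $\xi\ge2r_0$, and write $\chi_e$ for this function in the coordinates of
$e$. Define $X_i:K_i\to\R^4$ by $X_i=x$ outside the coordinate regions, and
within them by
\begin{equation}\label{eq:cell}
\begin{split}
 X_i&=\exp(\chi_e\Omega_e)\bigl[(1-\chi_e)x+\chi_eD_e\bigr]+\chi_eb_e,\\
 D_e&=\sqrt{a_e^2+\xi^2}\,\theta+\bigl(1+\ell(a_e)-z_{a_e}(\xi)\bigr)\omega_e .
\end{split}
\end{equation}
On $N_e$ this is a rigid motion of a Delaunay neck. Since $z_a$ is odd,
$X_i-X_j$ is constant there, with value
\begin{equation}\label{eq:edge-vector}
 V_e=2\bigl(1+\ell(a_e)\bigr)R_e\omega_e+b_e-b_{\bar e}.
\end{equation}
The outward normal $\nu$ is consequently defined on all of $N$. So is the
mean curvature of the normal graphs $X_i+w\nu$, for any sufficiently small
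function $w$ on $N$.

Let $g_0$ and $L=\Delta+|A|^2$ be the metric and the Jacobi operator for
$p=0$, $b=0$. Put $\zeta=1-\sum_{e\in E_i}\chi_e$ on $K_i$, and set
$$
 \rho=\zeta+\sum_{e\in E_i}\chi_e\sqrt{\eps_e^2+\xi^2},\qquad
 \hat g=\rho^{-2}g_0 .
$$
Our unknown is $h=(w,b,\mu)$, where $\mu$ assigns a vector $\mu_i\in\R^4$ to
each vertex. For such triples, and for functions $f$ on $N$, define
\begin{align*}
 \|h\|_i&=\|\rho^{-3/2}w\|_{C^{2,1/2}(K_i,\hat g)}
   +\max_{e\in E_i}|b_e|+|\mu_i|,\\
 \|f\|_i&=\|\rho^{1/2}f\|_{C^{0,1/2}(K_i,\hat g)} .
\end{align*}
We also write $|p|_i=\max_{e\in E_i}|p_e|$. With $L_0=\Delta_{S^3}+3$, put,
on $C_i$,
\begin{align*}
 \mathcal H_p(h)&=H(X_i+w\nu)-3+\zeta\langle\mu_i,x\rangle,\\
 \mathcal Lh&=Lw+\sum_{e\in E_i}L_0\bigl(\chi_e\langle b_e,x\rangle\bigr)
   -\zeta\langle\mu_i,x\rangle .
\end{align*}
The kernel of $L_0$ consists of the linear functions. In particular, the
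last two terms of $\mathcal Lh$ vanish on the necks.

\begin{lemma}\label{lem:nonlinear}
For admissible $p,p'$ and $\|h\|_i,\|h'\|_i\le\eps^{1/4}$, we have
\begin{align}
 \|\mathcal H_p(0)\|_i&\le C\eps^2,\label{eq:error}\\
 \|\mathcal H_p(h)-\mathcal H_p(h')+\mathcal L(h-h')\|_i
  &\le C\eps^{1/4}\|h-h'\|_i,\label{eq:linearization}\\
 \|\mathcal H_p(h)-\mathcal H_{p'}(h)\|_i
  &\le C(\eps^2+\|h\|_i)\,|p-p'|_i .\label{eq:parameter}
\end{align}
\end{lemma}

\begin{proof}
Consider first the complement of the necks. There $\rho\ge c$, and by
Lemma~\ref{lem:neck} the bracket in \eqref{eq:cell} differs from $x$ by
$a_e^2$ times a smooth function. The mean curvature is a smooth function of
the point, the parameters and the $2$-jet of $w$. When $a_e$, $b$ and $w$
vanish, the map takes values in the unit sphere for every $t_e$, so $H=3$.
This gives \eqref{eq:error} and \eqref{eq:parameter}. At the unit sphere,
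the variation $\chi_eb_e$ changes $H$ by $-L_0(\chi_e\langle b_e,x\rangle)$,
which gives \eqref{eq:linearization}.

On $N_e$, the mean curvature does not depend on $t_e$ or $b_e$. The
quantities $r/\rho$, $q$, $\psi$ and $\beta$ for $a=a_e$ are smooth
functions of $s_e$, $\rho$, $\xi/\rho$ and $\eps_e/\rho$, which range over a
fixed compact set. The vector field $\rho\,\partial_\xi$ preserves this
class of functions. Hence $\rho^{-1}dX_i$, $\nu$ and $d\log\rho$ have
uniformly bounded derivatives with respect to $\hat g$ and $s_e$, and
$\rho^{-1}dX_i$ is uniformly injective. It follows that
$\rho\,\mathcal H_p(h)$ is a smooth function, with uniform bounds, of the
point, $s_e$ and the $\hat g$-jet of order two of $w/\rho$. This function
vanishes when the jet does. Since $w/\rho=\rho^{1/2}(\rho^{-3/2}w)$, the
three estimates follow on $N_e$ from Taylor's theorem.
\end{proof}

\section{Correction of the mean curvature}\label{sec:correction}

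\subsection{An approximate inverse}

\begin{lemma}[Inverse on a neck]\label{lem:neck-inverse}
There is a linear operator assigning to $f\in C^{0,1/2}(N_e)$ a solution of
$Lw=f$ on $N_e$ with
$$
 \|\rho^{-3/2}w\|_{C^{2,1/2}(\{|\xi|\le2r_0/3\},\hat g)}
 \le C\|\rho^{1/2}f\|_{C^{0,1/2}(N_e,\hat g)} .
$$
It commutes with the isometries of $N_e$.
\end{lemma}

\begin{proof}
Here $a=\eps_e$ and $\rho=r$. Assume that the norm on the right is one. In
the coordinate $u=\int_0^\xi\beta r^{-1}d\xi$ we have
$\hat g=du^2+g_{S^2}$ and, by \eqref{eq:curvatures},
$$
 r^2L=\mathcal M+\Delta_{S^2},\qquad
 \mathcal M=\partial_u^2+\dot r\,\partial_u+6\psi^2-12r\psi+9r^2 .
$$
We decompose $f$ and $w$ into spherical harmonics.

For degrees zero and one, solve the ordinary differential equations with
zero Cauchy data at $u=0$. By \eqref{eq:psi},
$$
 \int\psi^2\,du\le C\int(1+a^2r^{-3})\,d\xi\le C .
$$
For $u\ge0$, the coefficients of $\mathcal M-\lambda$, $\lambda\in\{0,2\}$,
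differ by $O(\psi^2)$ from those of $\partial_u^2+\partial_u-\lambda$. The
characteristic roots of the latter are simple and at most one. By
Gronwall's inequality, the propagator from $u'$ to $u\ge u'$ has norm at
most $C\exp(u-u')$. Also $\partial_u\log r=1+O(\psi^2)$, so $r$ is
comparable to $a\exp u$. These components of $w$ are therefore bounded by
$$
 C\int_0^u\exp(u-u')\,r(u')^{3/2}\,du'\le Cr(u)^{3/2}.
$$
The case $u\le0$ is symmetric.

For the part of degree at least two, impose zero Dirichlet data on
$\partial N_e$. The function $y(u)=\|w(u,\cdot)\|_{L^2(S^2)}$ then satisfies
$(\mathcal M-6)y\ge-Cr^{3/2}$ wherever it is positive. Using
$\partial_ur=r\dot r$ and $\partial_u\dot r=\psi(2\psi-3r)$, we compute
$$
 r^{-\gamma}\mathcal Mr^\gamma
 =\gamma(\gamma+1)+(6+\gamma-\gamma^2)\psi^2-(12+3\gamma)r\psi+9r^2 .
$$
Since $r\le\psi\le1$ and $\psi^2\le r+q^2$, this yields
$$
 (\mathcal M-6)r^{3/2}\le\Bigl(-\frac94+\frac{21}4(r+q^2)\Bigr)r^{3/2},
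 \qquad (\mathcal M-6)r^{-1/2}\le-r^{-1/2}.
$$
Thus $B=r^{3/2}+6a^2r^{-1/2}$ satisfies $(\mathcal M-6)B\le-r^{3/2}$ and
$B\le7r^{3/2}$. At a positive maximum of $y/B$ we obtain $y/B\le C$. The same
argument proves uniqueness, so the Fredholm alternative gives existence.

In all degrees we now have $\|w(u,\cdot)\|_{L^2}\le Cr^{3/2}$. Interior
Schauder estimates on the cylinder complete the proof.
\end{proof}

\begin{lemma}[Approximate inverse]\label{lem:parametrix}
There is a linear map $f\mapsto Pf=(w,b,\mu)$ such that
$$
 \|Pf\|_i\le C\max_{d(i,j)\le1}\|f\|_j,\qquad
 \|\mathcal LPf-f\|_i\le C\eps^{1/4}\max_{d(i,j)\le1}\|f\|_j .
$$
The part of $Pf$ measured by $\|\cdot\|_i$ depends only on the edges, the
sizes and the restrictions $f|_{K_j}$ at the vertices $j$ with $d(i,j)\le1$.
The map $P$ commutes with Euclidean isometries preserving the network and
its sizes.
\end{lemma}

\begin{proof}
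Let $w_e$ be the solution from Lemma~\ref{lem:neck-inverse}. Fix an even
cutoff $\phi(\xi)$ equal to one for $|\xi|\le r_0/3$ and supported in
$|\xi|<2r_0/3$. Let $w^1$ equal $\phi w_e$ on each neck and zero elsewhere.
The function $f^1=f-Lw^1$ vanishes for $|\xi|\le r_0/3$, so its restriction
to $C_i$ is a function on $S^3$.

Choose the unique $\mu_i$ for which $f^1+\zeta\langle\mu_i,x\rangle$ is
orthogonal to the linear functions, and solve
$$
 L_0v_i=f^1+\zeta\langle\mu_i,x\rangle\quad\text{on }S^3
$$
with $v_i$ orthogonal to them as well. For $e\in E_i$, choose $b_e$ so that
$\langle b_e,x\rangle$ and $v_i$ have the same value and differential at
$\omega_e$. Put
$$
 \tilde v_i=v_i-\sum_{e\in E_i}\chi_e\langle b_e,x\rangle .
$$
For $\xi<r_0/3$ we have $L_0\tilde v_i=0$, and $\tilde v_i$ vanishes to
second order at $\omega_e$. Interior estimates bound $\xi^{-2}\tilde v_i$,
together with its scale-invariant derivatives, by $C\|f\|_i$ near
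$\omega_e$.

Let $\phi_\eps$ equal $1-\phi(r_0\xi/(3\sqrt\eps))$ on the necks and one
elsewhere. It vanishes for $|\xi|\le\sqrt\eps$ and equals one for
$|\xi|\ge2\sqrt\eps$. Set $w=w^1+\phi_\eps\tilde v_i$ on $C_i$. The first
estimate follows, and
$$
 \mathcal LPf-f=L(\phi_\eps\tilde v_i)-L_0\tilde v_i\quad\text{on }C_i .
$$
For $\xi\le2\sqrt\eps$, the right-hand side is $O(\|f\|_i)$ in
$C^{0,1/2}(\hat g)$, while $\rho^{1/2}\le C\eps^{1/4}$. For
$\xi\ge\sqrt\eps$, the coefficients of $\rho^2(L-L_0)$ are
$O(\eps_e/\rho)=O(\sqrt\eps)$ in $C^1(\hat g)$. This proves the second
estimate. Every step has the stated locality and invariance.
\end{proof}

\subsection{The corrected cells}

We recall the flux of \cite{KKS1989}. Let $\gamma_e$ be the image of
$\{\xi=0\}$ under $X_i+w\nu$, and let $\eta$ be the outward conormal of the
cell along it. Let $\mathbf a_e$ be the integral of the unit normal over any
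$3$-chain that closes this boundary component, oriented compatibly with the
cell. Define
$$
 \Phi_e=\frac1{4\pi\eps_e^2}\Bigl(\int_{\gamma_e}\eta-3\mathbf a_e\Bigr).
$$
Then $\Phi_{\bar e}=-\Phi_e$. If $\tilde\nu$ is the unit normal of the
graph, the divergence theorem gives
\begin{equation}\label{eq:balancing}
 \int_{C_i}(H-3)\tilde\nu=-4\pi\sum_{e\in E_i}\eps_e^2\Phi_e .
\end{equation}
For $h=0$, the edge vector and the flux are
\begin{equation}\label{eq:model}
 V_e^0=2\bigl(1+\ell(a_e)\bigr)R_e\omega_e,\qquad
 \Phi_e^0=\exp(2s_e)(1-a_e)R_e\omega_e .
\end{equation}

\begin{proposition}\label{prop:cells}
Let $\eps$ be sufficiently small. For every admissible $p$ there is a
solution $h(p)$ of $\mathcal H_p(h)=0$ with $\sup_i\|h(p)\|_i\le C\eps^2$.
Write $\mathcal R_e(p)=(V_e-V_e^0,\Phi_e-\Phi_e^0)$ for this solution.
\begin{enumerate}
\item We have $|\mathcal R_e(p)|\le C\eps^2$ and
\begin{equation}\label{eq:decay}
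 |\mathcal R_e(p)-\mathcal R_e(p')|
 \le C\eps^2\sum_{e'}2^{-d(e,e')}|p_{e'}-p'_{e'}| .
\end{equation}
\item If two networks and their sizes agree within graph distance $k$ of
$e$, their values of $\mathcal R_e(0)$ differ by at most $C\eps^22^{-k}$.
\item The vectors $V_e(0),\Phi_e(0)$ are equivariant under the Euclidean
isometries preserving the network and its sizes.
\item If $\sum_{e\in E_i}\eps_e^2\Phi_e=0$, then $X_i+w\nu$ has $H=3$ on $K_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $T_pf=f+\mathcal H_p(Pf)$. Let $C_0$ be twice the constant in
\eqref{eq:error}, and consider the functions with
$\sup_i\|f\|_i\le C_0\eps^2$. For small $\eps$, Lemmas~\ref{lem:nonlinear}
and~\ref{lem:parametrix} give
\begin{equation}\label{eq:contraction}
 \|T_pf-T_{p'}f'\|_i
 \le\frac12\max_{d(i,j)\le1}\|f-f'\|_j+C\eps^2|p-p'|_i .
\end{equation}
Hence $T_p$ is a contraction of this set into itself. Let $f(p)$ be its
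fixed point, and put $h(p)=Pf(p)$. Iteration of \eqref{eq:contraction} gives
$$
 \|h(p)-h(p')\|_i\le C\eps^2\sum_j2^{-d(i,j)}|p-p'|_j .
$$

By \eqref{eq:edge-vector}, $V_e-V_e^0=b_e-b_{\bar e}$. After dilation by
$\eps_e^{-1}$, the vector $R_e^{-1}\Phi_e$ is an integral over $S^2$ of a
smooth function of $\theta$, $\eps_e$, $s_e$ and the $\hat g$-jet of order
one of $w/\rho$. This jet is $O(\|h\|_i)$, and (1) follows.

For (2), the inequality \eqref{eq:contraction} with $p=p'=0$ compares the
two fixed points at every vertex whose neighbors have the same edges and
sizes in both networks. It can be iterated at least $k-C$ times. Assertion
(3) follows from the uniqueness of the fixed point.

Finally, $H-3=-\zeta\langle\mu_i,x\rangle$ on $K_i$. Under the hypothesis of
(4), formula \eqref{eq:balancing} becomes
$\int_{C_i}\zeta\langle\mu_i,x\rangle\tilde\nu=0$. The matrix of this linear
equation for $\mu_i$ is close to the positive definite matrix
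$\int_{S^3}\zeta\,xx^T$. Therefore $\mu_i=0$.
\end{proof}

\section{Proof of the realization theorem}\label{sec:realization}

\subsection{Flows on the cubic lattice}

Let $\mathcal E$ be the Hilbert space of square summable functions $Y$ from
the oriented edges of a layer to $\R^4$ with $Y_{\bar e}=-Y_e$. Its inner
product is $\frac12\sum_e\langle Y_e,Y'_e\rangle$. For $e$ running from $i$
to $j$, write $(dU)_e=U_j-U_i$, and put $\dv Y(i)=\sum_{e\in E_i}Y_e$. Let
$\mathcal G\subset\mathcal E$ be the closure of the set of $dU$ with $U$
finitely supported. Summation by parts shows that
$$
 \mathcal G^\perp=\{Y\in\mathcal E:\dv Y=0\}.
$$
The next lemma is a standard form of the transience of $\Z^3$; see
\cite{Woess2000}.

\begin{lemma}\label{lem:transience}
Every $Y\in\mathcal G$ equals $dU$ for some $U$ with $\sup|U|\le C\|Y\|$. For
each vertex $o$ and unit vector $\omega\in\R^4$, there is $J\in\mathcal E$
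with $\|J\|\le C$ whose divergence is $\omega$ at $o$ and zero elsewhere.
\end{lemma}

\begin{proof}
The Sobolev inequality in $\R^3$, applied to the multilinear interpolation
of a finitely supported $U$, gives
$\sup|U|\le\|U\|_{\ell^6}\le C\|dU\|$. Passing to the closure proves the
first assertion. In particular, $dU\mapsto-\langle U_o,\omega\rangle$
extends to a bounded functional on $\mathcal G$. The vector $J$ representing
it has the required divergence.
\end{proof}

\begin{remark}\label{rem:plane}
Both assertions fail for $\Z^2$, whose fundamental solution grows
logarithmically. This is the obstruction to the analogous construction in
$\R^3$.
\end{remark}

\subsection{Closing and balancing}

\begin{proof}[Proof of Theorem~\ref{thm:realization}]
Apply Proposition~\ref{prop:cells} to $\Gamma_m$, with sizes
$$
 \eps_e=\eps\ \text{ on the layers},\qquad
 \eps_e=\eps^{3/2}\ \text{ on the column}.
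$$

\smallskip\noindent\emph{1. The periodic reference.}
Fix a layer, and let $o$ be its vertex on the column. Let $V^*,\Phi^*$ be
the edge vectors and fluxes for $p=0$ on the network formed by this layer
alone. By Proposition~\ref{prop:cells}(3), they are invariant under lattice
translations and under reflection in the hyperplane of the layer. Thus they
depend only on $\omega_e$, are odd in $\omega_e$, and are horizontal.
Consequently
\begin{equation}\label{eq:periodic}
 \dv\Phi^*=0,\qquad V^*_e=\Lambda\omega_e,
\end{equation}
where $\Lambda:\R^3\to\R^3$ is linear and $|\Lambda-2\Id|\le C\eps$. By
Proposition~\ref{prop:cells}(2), the corresponding vectors for $\Gamma_m$
satisfy
\begin{equation}\label{eq:initial}
 \|V(0)-V^*\|_{\mathcal E}+\|\Phi(0)-\Phi^*\|_{\mathcal E}\le C\eps^2 .
\end{equation}

Take $J$ from Lemma~\ref{lem:transience}, with $\omega=\pm\be_4$ the
direction in which the column leaves $o$. We shall find $p$ such that
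\begin{equation}\label{eq:discrete}
\begin{gathered}
 V-V^*\in\mathcal G,\qquad \Phi-\Phi^*+\eps J\in\mathcal G^\perp
 \quad\text{on each layer},\\
 \Phi_e=\omega_e\quad\text{on the column}.
\end{gathered}
\end{equation}

\smallskip\noindent\emph{2. The rescaled equations.}
Split each vector $Y_e$ into its components $Y_e^\parallel$ along $\omega_e$
and $Y_e^\perp$ orthogonal to it. Define
$$
 SY=Y^\parallel+\eps^{-1/2}Y^\perp,\qquad
 B_1Y=2Y^\parallel+Y^\perp,\qquad
 B_2Y=2\kappa Y^\parallel+2Y^\perp .
$$
In place of $p$, use the unknown
$$
 y_e=s_e\omega_e+\eps^{-1/2}t_e\ \text{ on the layers},\qquad
 y_e=s_e\omega_e+t_e\ \text{ on the column}.
$$
Let $\|y\|_*$ be the largest of its $\mathcal E$-norms on the layers and its
supremum on the column. If $\|y\|_*\le\eps^{1/4}$, then $p$ is admissible.
On that ball, define $g_1,g_2$ on the layers by
\begin{align*}
 S(\Phi-\Phi^*+\eps J)&=B_1y+g_1(y),\\
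 \eps^{-1}S^{-1}(V-V^*)&=B_2y+g_2(y).
\end{align*}
On the column, put $\Phi-\omega=B_1y+g_1(y)$ and $g_2=0$. We claim that
\begin{equation}\label{eq:remainders}
 \|g_k(0)\|_*\le C\sqrt\eps,\qquad
 \|g_k(y)-g_k(y')\|_*\le C\eps^{1/4}\|y-y'\|_*\qquad(k=1,2).
\end{equation}

The first estimate follows from \eqref{eq:initial},
$\|\eps SJ\|\le C\sqrt\eps$, and $\Phi_e(0)=\omega_e+O(\eps^{3/2})$ on the
column.

For the second, consider first the terms \eqref{eq:model}. On a layer write
$t_e=\sqrt\eps\,\tau$, so that $y_e=s\omega_e+\tau$. Since
$R_e\omega_e=\cos|t_e|\,\omega_e+|t_e|^{-1}\sin|t_e|\,t_e$, we have
\begin{align*}
 S\Phi_e^0&=\exp(2s)(1-a_e)
  \Bigl(\cos|t_e|\,\omega_e+\frac{\sin|t_e|}{|t_e|}\,\tau\Bigr),\\
 \eps^{-1}S^{-1}V_e^0&=2\bigl(1+\ell(a_e)\bigr)
  \Bigl(\frac{\cos|t_e|}{\eps}\,\omega_e+\frac{\sin|t_e|}{|t_e|}\,\tau\Bigr).
\end{align*}
The $\tau$-derivative of $\eps^{-1}\cos|t_e|$ is $O(|\tau|)$. By
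\eqref{eq:length}, the $s$-derivative of $\eps^{-1}\ell(a_e)$ is
$\kappa+O(\eps^{1/4})$. The differentials of the two expressions with
respect to $y_e$ are therefore $B_1+O(\eps^{1/4})$ and
$B_2+O(\eps^{1/4})$. On the column, the differential of $\Phi^0_e$ is
likewise $B_1+O(\eps^{1/4})$.

Next, the kernel $2^{-d(e,e')}$ defines a bounded operator for
$\|\cdot\|_*$. Its row and column sums are bounded, because $\Gamma_m$ has
cubic growth. This controls the contributions from layers to layers, by
Schur's test, and all contributions to the column. For $e$ in a layer, the
sum of the kernel over the column is at most $C2^{-d(e,o)}$, which is square
summable. By \eqref{eq:decay}, the terms $\mathcal R_e$ thus add at most
$C\eps^{-1}\eps^2$ to the Lipschitz constants. This proves
\eqref{eq:remainders}.

\smallskip\noindent\emph{3. Solution of the discrete problem.}
Put $\mathcal K=S^{-1}\mathcal G$. As $S$ is symmetric and invertible,
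$\mathcal K$ is closed and $\mathcal K^\perp=S\mathcal G^\perp$. On a layer,
\eqref{eq:discrete} reads
\begin{equation}\label{eq:linear-discrete}
 B_1y+g_1\in\mathcal K^\perp,\qquad B_2y+g_2\in\mathcal K .
\end{equation}
Regard $g_1,g_2\in\mathcal E$ as given. In terms of $v=B_2y+g_2$, the problem
is to find $v\in\mathcal K$ with
$$
 \langle B_1B_2^{-1}v,v'\rangle
 =\langle B_1B_2^{-1}g_2-g_1,v'\rangle\qquad\text{for all }v'\in\mathcal K .
$$
The symmetric operator $B_1B_2^{-1}$ has the two positive eigenvalues
$1/\kappa$ and $1/2$. By the Lax--Milgram lemma, \eqref{eq:linear-discrete}
has a unique solution, and $\|y\|\le C(\|g_1\|+\|g_2\|)$ with $C$
independent of $\eps$. On the column the solution is $y=-B_1^{-1}g_1$.

Compose this linear solution operator with $y\mapsto(g_1(y),g_2(y))$. By
\eqref{eq:remainders}, the result is a contraction of the ball
$\|y\|_*\le\eps^{1/4}$ into itself. Its fixed point solves
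\eqref{eq:discrete} and satisfies
\begin{equation}\label{eq:solution}
 \|y\|_*\le C\sqrt\eps,\qquad
 \|V-V^*\|_{\mathcal E}=\eps\|S(B_2y+g_2)\|_{\mathcal E}\le C\eps .
\end{equation}

\smallskip\noindent\emph{4. Assembly of the cells.}
By \eqref{eq:periodic} and \eqref{eq:discrete}, the sum of $\eps_e^2\Phi_e$
over the layer edges at a vertex is $-\eps^3\dv J$. At $o$ this cancels the
contribution $\eps^3\omega$ of the column, and elsewhere in the layer it is
zero. At an interior vertex of the column the two fluxes are opposite.
Proposition~\ref{prop:cells}(4) now gives $H=3$ on every cell.

By Lemma~\ref{lem:transience} and \eqref{eq:solution}, on each layer
$V_e=\Lambda\omega_e+(dU)_e$ with $\sup|U|\le C\eps$. No cycle of $\Gamma_m$
contains an edge of the column. Hence there are points $c_i$ with
$c_j-c_i=V_e$ for every edge, and they satisfy assertions (1) and (2). By
\eqref{eq:edge-vector}, the maps $c_i+X_i+w\nu$ agree on the necks. They
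define an immersion $F:N\to\R^4$ with $H=3$. The manifold $N$ is connected,
and Lemma~\ref{lem:neck} gives
\begin{equation}\label{eq:closeness}
 |F-c_i-x|\le C\sqrt\eps\quad\text{on }C_i .
\end{equation}
This proves (3).

By (1) and (2), centers of distinct nonadjacent vertices are at distance at
least $5/2$, and the number of centers in a ball of radius $R\ge1$ is at
most $CR^3$. Since the cells are compact and have bounded volume, $F$ is
proper and has cubic volume growth.

\smallskip\noindent\emph{5. Embeddedness and curvature.}
Suppose that two distinct points have the same image. By
\eqref{eq:closeness}, they lie in one cell or in adjacent cells. Outside the
regions $\xi<r_0/2$, the map $F-c_i$ is $C^1$-close on $C_i$ to the
inclusion of the unit sphere. Together with (1) and \eqref{eq:closeness},
this forces both points to lie in one neck $N_e$.

Put $a=a_e\ge\eps^{3/2}/2$. On each of the regions $\xi\ge-a$ and $\xi\le a$
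of the Delaunay neck, intrinsic and Euclidean distances are uniformly
comparable. Indeed, $z_a$ is increasing, $z_a'\ge c$ for $|\xi|\le2a$, and
$|dr/d\xi|\ge c$ for $|\xi|\ge a$. Since $|d(w\nu)|\le C\eps^2$, the map $F$
is injective on each region. The two points must therefore satisfy $\xi>a$
and $\xi<-a$, respectively. For $|\xi|\ge a$, however, \eqref{eq:psi} gives
$$
 |z_a(\xi)|\ge c(a+\xi^2)\ge ca^{1/4}\rho^{3/2}\ge c\eps^{3/8}\rho^{3/2},
$$
whereas $|w|\le C\eps^2\rho^{3/2}$. Their images thus lie on opposite sides
of the hyperplane through the waist, a contradiction.

Hence $M=F(N)$ is properly embedded, and it is smooth by elliptic
regularity. On a neck, $\psi/r=1+a^2(1-a)r^{-3}$, and the normal graph
changes the principal curvatures \eqref{eq:curvatures} by
$O(\eps^2\rho^{-1/2})$. Consequently $|A|\le C\eps^{-3/2}$ on $M$, while
$|A|\ge10$ on every waist and $|A|\le2$ wherever $\rho\ge\sqrt\eps$. This
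proves (4).
\end{proof}

\section{Slabs and half-spaces}\label{sec:slabs}

Let
$$
 \mathcal D=\{\pm\be_k\pm\be_l:1\le k<l\le3\}\subset\R^3 .
$$
These are the differences of length $\sqrt2$ between edge midpoints of the
lattice $2\Z^3$. All other nonzero differences have length at least two.
Only finitely many reflections preserve $\mathcal D$. We may therefore fix
$Q\in SO(3)$ so that no reflection of $\R^3$ preserves both $\mathcal D$ and
$Q\mathcal D$. In particular, $Q\mathcal D\ne\mathcal D$.

\begin{lemma}\label{lem:mirror}
For this $Q$, finite $m$ and sufficiently small $\eps$, the hypersurface $M$
of Theorem~\ref{thm:realization} has no hyperplane of symmetry.
\end{lemma}

\begin{proof}
By assertions (2) and (3) of that theorem, $M$ is at finite Hausdorff
distance from a horizontal hyperplane. A reflection preserving $M$ therefore
preserves the smallest horizontal slab containing it. Its mirror is either
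vertical or the middle hyperplane of the slab. Outside a compact set, the
reflection preserves each layer in the first case and interchanges the
layers in the second.

The reflection also preserves the set $\{|A|\ge10\}$. Consider the
differences of length between $1$ and $1.7$ between points of this set in
one layer, far from the column. By assertions (2) and (4), they form a set
within Hausdorff distance $C\sqrt\eps$ of $\mathcal D$ for the lower layer,
and of $Q\mathcal D$ for the upper layer.

Suppose that mirrors exist for a sequence $\eps\to0$. If infinitely many are
horizontal, then $\mathcal D=Q\mathcal D$. Otherwise, the linear parts of a
subsequence converge to a reflection of $\R^3$ preserving both $\mathcal D$
and $Q\mathcal D$. Each alternative contradicts the choice of $Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After a dilation, we may assume that $H=3$. First let $n=3$. For each
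hypersurface in Theorem~\ref{thm:realization}, a horizontal hyperplane lies
in a bounded neighborhood of it. Every half-space or slab containing the
hypersurface is therefore horizontal.

Let $M_1$ correspond to $m=\infty$. The heights of the centers in its layer
are bounded by (2). Along the column they increase by at least one at each
step, by (1). Thus the height is bounded below and unbounded above on
$M_1$, so $M_1$ lies in a half-space and in no slab.

Let $M_2$ correspond to an integer $m>W+2$, with $Q$ and $\eps$ as in
Lemma~\ref{lem:mirror}. It lies in a slab, every such slab has width greater
than $W$, and it has no hyperplane of symmetry.

For $n>3$, take $M_1\times\R^{n-3}$ and $M_2\times\R^{n-3}$. These are
connected and properly embedded, with the same mean curvature, bounded
second fundamental form and volume growth $O(R^n)$. Every half-space or slab
containing one of them is a product with $\R^{n-3}$, and so is every
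hyperplane parallel to such a slab. Both assertions therefore follow from
the case $n=3$.
\end{proof}

\end{document}
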